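\documentclass[12pt]{article}
\usepackage{a4wide}
\usepackage{amsthm}
\usepackage{amsfonts}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{cite}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\def\ZZ{{\mathbb Z}}
\def\FF{{\mathbb F}}
\def\tow{\operatorname{tow}}
\def\rs{\operatorname{rs}}
\newcommand{\scalar}[2]{\left\langle #1,#2\right\rangle}

\begin{document}

\title{Weak regularity and the Ruzsa--Szemer\'edi problem for cliques}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
An $n$-vertex graph in which every edge lies in exactly one copy of $K_h$, $h\ge 3$, has $o(n^2)$ edges.
Fox's proof of the removal lemma, which iterates a weak form of regularity, bounds the number of edges by $n^2/2^{\Omega(\log^* n)}$,
while constructions of Behrend type give only $n^2/2^{O(\sqrt{\log n})}$ edges.
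We show that the maximum is $n^2/2^{\Theta(\log^* n)}$ for every $h\ge 5$.
We also show that the removal lemma requires a tower of height $\Theta(\log\varepsilon^{-1})$
for every graph whose core has a $3$-connected subgraph with at least five vertices, e.g.~for the Petersen graph.
Both results rest on a universality theorem:
every relation decided by a Boolean circuit of size $n$ can be forced by pairwise constraints of density $2^{-O(\log^* n)}$.
\end{abstract}

\section{Introduction}
\label{sec-intro}

A basic question of extremal graph theory is how complicated a structure can be forced by finitely many subgraph densities.
A natural measure of complexity is given by the weak regularity lemma of Frieze and Kannan~\cite{FK}.
Cooper, Kaiser, Kr\'al' and Noel~\cite{CKKN} forced a tower function inside a graphon and
obtained a finitely forcible graphon whose weak regular partitions are almost as large as possible.
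Cooper, Kr\'al' and Martins~\cite{CKM} then showed that every graphon is a part of a finitely forcible one.
These results use large systems of constraints designed for the purpose.
We consider the question for the simplest constraint of all, namely that the density of one given graph $H$ is close to zero.

The structure of graphs with few copies of $H$ is described by the removal lemma~\cite{RS,EFR}.
It states that for every $\varepsilon>0$ there is $\delta>0$ such that
every $n$-vertex graph with fewer than $\delta n^{|H|}$ copies of $H$ can be made $H$-free by deleting at most $\varepsilon n^2$ edges.
Let $\delta_H(\varepsilon)$ be the supremum of such $\delta$.
Set $\tow(0)=1$ and $\tow(k+1)=2^{\tow(k)}$, and let $\log^* n$ be the least $k$ with $\tow(k)\ge n$.
Fox~\cite{Fox} proved that for every $H$ there is $a_H$ such that
\begin{equation}
\delta_H(\varepsilon)^{-1}\le\tow\left(\left\lceil a_H\log\varepsilon^{-1}\right\rceil\right)\qquad\mbox{for all $0<\varepsilon\le 1/2$.}
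\label{eq-fox}
\end{equation}
In the form given in~\cite{CF13}, his proof applies the weak regularity lemma $O(\log\varepsilon^{-1})$ times and loses an exponential each time.

The removal lemma originates in the following extremal problem.
Let $\rs(n,K_h)$ be the largest number of edges of an $n$-vertex graph in which every edge lies in exactly one copy of $K_h$.
The case $h=3$ is the $(6,3)$-problem of Ruzsa and Szemer\'edi~\cite{RS}.
Behrend's construction~\cite{Beh} (see also~\cite{EFR}) and (\ref{eq-fox}) give
$$\frac{n^2}{2^{O(\sqrt{\log n})}}\le\rs(n,K_h)\le\frac{n^2}{2^{\Omega(\log^* n)}}$$
for every fixed $h\ge 3$.
Tower-type bounds are known to be necessary in regularity lemmas~\cite{Gow,CF12,MS}, and
removal lemmas for infinite families of graphs can require arbitrarily large bounds~\cite{GS}.
These results say nothing about a single graph $H$.
There, the published lower bounds on $\delta_H(\varepsilon)^{-1}$ are of Behrend type~\cite{RS,Alon}, hence only quasipolynomial;
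see the surveys~\cite{CF13,GS25}.
We show that the upper bound is the truth for all cliques with at least five vertices.

\begin{theorem}
\label{thm-main}
For every fixed $h\ge 5$, it holds that $\rs(n,K_h)=n^2/2^{\Theta(\log^* n)}$.
\end{theorem}

\noindent Theorem~\ref{thm-main} implies that (\ref{eq-fox}) is tight for $K_h$ up to the constant $a_H$.
It is the stronger of the two statements:
no general way is known of turning a graph with few copies of $K_h$ into one where the copies are edge-disjoint,
see Fox and Zhao~\cite{FZ} for a discussion of the case of triangles.

For the removal lemma itself, neither cliques nor a large chromatic number are needed.
We say that a graph is {\em admissible} if it has at least five vertices, it is $3$-edge-connected, and
it stays connected after deleting the two ends of any edge.
The {\em core} of $H$ is a smallest subgraph of $H$ to which $H$ has a homomorphism.

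\begin{theorem}
\label{thm-removal}
If the core of a graph $H$ has an admissible induced subgraph, then there is $c>0$ such that
$\delta_H(\varepsilon)^{-1}\ge\tow\left(\left\lfloor c\log\varepsilon^{-1}\right\rfloor\right)$ for all sufficiently small $\varepsilon>0$.
\end{theorem}

\noindent The hypothesis holds whenever the core has a $3$-connected subgraph with at least five vertices,
so it holds for sparse $3$-chromatic graphs such as the Petersen graph.
It also holds whenever $\chi(H)\ge 4$ and the core is not $K_4$.
Indeed, a minimal induced subgraph of the core with chromatic number $\chi(H)$
has no clique cutset and is $3$-edge-connected~\cite{Dir}.
Our method does not apply to $K_3$ and $K_4$.

Both theorems come from Theorem~\ref{thm-force} below,
which can be viewed as a counterpart of the universality of finitely forcible graphons.
Place data at the vertices of an admissible graph and let each edge test the data at its two ends.
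We show that every condition decided by a circuit of size $n$ can be forced by such tests,
while each test accepts a $2^{-O(\log^* n)}$ fraction of all pairs.
The main step halves the size of the circuit using only tests that accept almost all pairs.
This step is nearly free, so it can be repeated many times.
It leaves behind a few entries of the data to be looked up, and
the entries from all the repetitions are checked together at the cost of one constant factor.

The proof uses several ideas from elsewhere.
Equations are enforced by convexity as in~\cite{Beh}, and
the use of concentration to keep almost all pairs appears in the work of Alon, Moitra and Sudakov~\cite{AMS}.
The test in Subsection~\ref{sub-lookups} adapts a construction of Fischer et al.~\cite{FLNRRS}.
Subsection~\ref{sub-linear} uses Shamir's secret sharing~\cite{Sha} and the multiplication of shares from~\cite{BGW}, in the spirit of~\cite{IKOS}.
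Finally, Subsection~\ref{sub-dot} exploits the fact that
a sum of symmetric random variables with heavy tails need not be centred at zero,
see Chen and Shepp~\cite{CS} and Rubin and Sellke~\cite{RuS}.

\section{Forcing by tests}
\label{sec-tests}

Throughout the paper, $G=(V,E)$ is a fixed admissible graph with $h$ vertices.
Implicit constants depend only on $G$ (and on $H$ in Section~\ref{sec-removal}), and $\log$ is the binary logarithm.

A {\em relation} is a subset $R$ of a product $X=\prod_{u\in V}X_u$ of finite sets.
We think of the coordinate $x_u$ as the data held by the vertex $u$.
A {\em test} is a condition that involves only the data held by the two ends of an edge of $G$.
A relation has {\em size} at most $n$ if it is decided by a Boolean circuit with at most $n$ gates of fan-in at most two, inputs included,
where each input is an arbitrary $\{0,1\}$-valued function of a single coordinate $x_u$.

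Suppose that each vertex $u$ gets additional data $z_u$ from a finite non-empty set $Z_u$, and let $Z=\prod_{u\in V}Z_u$.
Consider a relation $R'\subseteq\prod_{u\in V}(X_u\times Z_u)$ and a collection of tests on the extended data.
For $x\in X$, let $S_x$ be the set of those $z\in Z$ such that $(x,z)$ lies in $R'$ and passes all the tests.
We say that this is a {\em reduction} of $R$ to $R'$ with {\em efficiency} $\gamma>0$ if there is a real $M>0$ such that
\begin{enumerate}
\item[(R1)] $S_x=\emptyset$ for every $x\notin R$,
\item[(R2)] $|S_x|\ge\gamma M$ for every $x\in R$, and
\item[(R3)] for every $x\in R$ and $uv\in E$, at most $M/(|Z_u||Z_v|)$ elements of $S_x$ have any prescribed values of $z_u$ and $z_v$.
\end{enumerate}
The {\em length} of the reduction is $\log|Z|$.
If $R'$ is the whole product, so that only the tests matter, we say that $R$ is {\em forced}.

Reductions can be composed.
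Suppose that $R$ reduces to $R'$ with sets $S_x$ and that $R'$ reduces to $R''$ with sets $S'_{(x,z)}$.
If we use both collections of tests, then the set associated with $x$ is $\{(z,z'):z\in S_x,\;z'\in S'_{(x,z)}\}$.
Hence $R$ reduces to $R''$, the efficiencies and the numbers $M$ multiply, and the lengths add up.
Further conditions can also be carried along:
a reduction of $R$ to $R'$ is a reduction of $R\cap R_1$ to $R'\cap(R_1\times Z)$ for every $R_1\subseteq X$.

\begin{theorem}
\label{thm-force}
Every relation of size at most $n$, $n\ge 16$, can be forced with efficiency $2^{-O(\log^* n)}$ and length $O(n\log\log n)$.
\end{theorem}

We next introduce a special class of relations, for which the additional data can be much shorter than the original data.
Given a sufficiently large integer $N$, set
$$\ell=\lceil\log N\rceil\qquad\mbox{and}\qquad\lambda=\lceil\log\ell\rceil\;\mbox{,}$$
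and let $Q$ be the product of the $\lambda^3$ smallest primes larger than $h$.
These primes are at most $\lambda^4$, so $\lambda^3\le\log Q\le 4\lambda^3\log\lambda$.
In particular, $Q$ grows faster than every power of $\ell$ and slower than every positive power of $N$.
The letter $d$ will always denote an integer with
\begin{equation}
Q^{50}\le d\le N\;\mbox{.}
\label{eq-d}
\end{equation}

A {\em frame} is an induced cycle of $G$ with its vertices labelled $w,v_0,\ldots,v_m$ in a cyclic order.
Vectors $p_v\in\ZZ_Q^d$ indexed by the vertices of a frame form a {\em progression} if $p_{v_i}=p_{v_0}+ip_w$ for every $i$.
Any two of the coefficient vectors $(0,1),(1,0),\ldots,(1,m)$ have a determinant invertible modulo $Q$.
Hence, any two vectors of a progression can be prescribed arbitrarily and determine the rest, and
any three satisfy a linear equation with invertible coefficients.

For arbitrary vectors $p_v$, identify $\ZZ_Q$ with $\{0,\ldots,Q-1\}$ and set $y_i=p_{v_{i-1}}+p_w-p_{v_i}\in\ZZ^d$.
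It holds that
\begin{equation}
\sum_{i=1}^m\|y_i\|^2=\sum_{i=1}^m\|p_{v_{i-1}}-p_{v_i}\|^2+\left(2\scalar{p_w}{p_{v_0}}+m\|p_w\|^2\right)-2\scalar{p_w}{p_{v_m}}\;\mbox{.}
\label{eq-form}
\end{equation}
The right side has one term $q_e$ for each edge $e$ of the frame, and $q_e$ depends only on the vectors at the ends of $e$.
Let $\mu_e$ be the mean of $q_e$ when these two vectors are independent and uniform.
The vectors $p_v$ are {\em typical} if $|q_e-\mu_e|\le d/Q^2$ for every edge $e$ of the frame.
For independent uniform ends, $q_e$ has variance $O(dQ^4)$,
so this inequality fails with probability $O(Q^8/d)=O(1/Q)$ by Chebyshev's inequality.
A {\em progression relation} is a relation stating that certain vectors $p_v$, each a function of $x_v$, form a typical progression on a frame.

\begin{proposition}
\label{prop-prog}
An intersection of $O(1)$ progression relations and of a relation of size at most $d$
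can be forced with efficiency $2^{-O(\log^* N)}$ and length $O(d\lambda^2)$.
\end{proposition}

\noindent Theorem~\ref{thm-force} and Proposition~\ref{prop-prog} are proven in Section~\ref{sec-forcing}.
We first derive the two main results from them.

\section{Edge-disjoint cliques}
\label{sec-cliques}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
Suppose that every edge of an $n$-vertex graph with $\varepsilon n^2$ edges lies in exactly one copy of $K_h$.
The graph has fewer than $n^2$ copies of $K_h$, and $\varepsilon n^2/\binom{h}{2}$ deletions are needed to destroy them.
By (\ref{eq-fox}), $n^{h-2}$ is at most a tower of height $O(\log\varepsilon^{-1})$, which gives the upper bound.

For the lower bound, let $G=K_h$, which is admissible, and let $n$ be large. Set
$$m=\lfloor n/h\rfloor\;\mbox{,}\quad t=\binom{h}{3}\;\mbox{,}\quad L=\log\left(2h^2m^{h-2}\right)\;\mbox{,}\quad N=\lceil L\rceil\;\mbox{,}\quad d=\left\lceil\frac{2L}{t\log Q}\right\rceil\;\mbox{,}$$
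and $b=\lceil t\log Q\rceil$. Note that (\ref{eq-d}) holds.
Fix one frame on each triangle of $K_h$.
Let $x_u$ consist of a vector in $\ZZ_Q^d$ for each triangle containing $u$ and of a string in $\ZZ_2^b$.
Let $R$ state that the vectors on each triangle form a typical progression and that the $h$ strings sum to zero.
By Proposition~\ref{prop-prog}, $R$ can be forced with efficiency $\gamma=2^{-O(\log^* n)}$ and length $O(d\lambda^2)=o(L)$.
Set $\theta=\log(|Z|/M)$.
Properties (R2) and (R3) give $1\le M\le|Z|/\gamma$, and so $|\theta|=o(L)$.

We next adjust the construction to the given $n$. Set
$$j=\left\lfloor\frac{L-\theta}{t\log Q}\right\rfloor\le d\;\mbox{,}\qquad j'=\left\lceil L-\theta-jt\log Q\right\rceil\le b\;\mbox{,}\qquad\delta=Q^{-jt}2^{-j'}2^{-\theta}\;\mbox{.}$$
It holds that $2^{-L-1}<\delta\le 2^{-L}$ and $Q^{jt}=m^{h-2+o(1)}$.
A uniformly random family of progressions on the $t$ triangles is typical with probability at least $1/2$.
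So we can fix the last $d-j$ coordinates of these progressions in such a way that at least half of the completions are typical.
We restrict each $X_u$ to the elements that have these fixed coordinates and whose string ends with $b-j'$ zeros.
This does not affect (R1)--(R3).

Let $\Gamma$ be the $h$-partite graph with parts $X_u\times Z_u$,
where two vertices from different parts are adjacent if they pass the tests on the corresponding edge of $K_h$.
The copies of $K_h$ in $\Gamma$, which we call cliques, are the pairs $(x,z)$ with $z\in S_x$.
Choose one vertex from each part uniformly and independently.
The linear equations in the definition of $R$ hold with probability $Q^{-jt}2^{-j'}$, and
this stays true after conditioning on any two of the chosen vertices.
Hence, the chosen vertices form a clique with probability
\begin{itemize}
\item at least $\gamma\delta/2$, by (R2),
\item at most $\delta$ conditioned on any two of them, by (R1) and (R3), and
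\item at most $Q^{-j\left(t-\binom{s}{3}\right)}$ conditioned on any $s$ of them, by (R1).
\end{itemize}

Now sample $m$ vertices from each part independently, treating repeated samples as distinct vertices, and let $\Gamma'$ be the resulting graph.
Condition on a particular $h$-tuple of samples being a clique.
The expected number of other cliques that share exactly two vertices with it is at most $\binom{h}{2}m^{h-2}\delta\le 1/4$.
For $3\le s<h$, the expected number of cliques that share exactly $s$ vertices with it is at most $m^{\alpha+o(1)}$, where
$$\alpha=h-s-(h-2)\left(1-\frac{1}{t}\binom{s}{3}\right)=(s-2)\left(\frac{s(s-1)}{h(h-1)}-1\right)<0\;\mbox{.}$$
Consequently, with conditional probability at least $1/2$, the clique shares no edge with another clique of $\Gamma'$.
Call such cliques isolated.
Some choice of $\Gamma'$ has at least $m^h\gamma\delta/4\ge\gamma m^2/(16h^2)$ isolated cliques.
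In their union, every edge lies in exactly one copy of $K_h$.
We conclude that $\rs(n,K_h)=\Omega(\gamma n^2)$.
\end{proof}

\section{The removal lemma}
\label{sec-removal}

The passage from a graph to its core in the next proof follows Alon~\cite{Alon}.

\begin{proof}[Proof of Theorem~\ref{thm-removal}]
Let $K$ be the core of $H$, let $\rho:H\to K$ be a homomorphism, and let $G$ be an admissible induced subgraph of $K$.
For a large integer $b$, let $X_u=\ZZ_2^b$ and let $R$ state that $\sum_{u\in V}x_u=0$.
By Theorem~\ref{thm-force}, $R$ can be forced with efficiency $\gamma=2^{-O(\log^* b)}$.

Define a graph $\Gamma_0$ with one part for each vertex $u$ of $K$.
The part is $X_u\times Z_u$ if $u\in V$, and it is a single vertex otherwise.
Parts that correspond to an edge of $G$ are joined according to the tests,
parts that correspond to another edge of $K$ are joined completely, and there are no other edges.
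The copies of $K$ that have each vertex $u$ in the part of $u$ correspond to the pairs $(x,z)$ with $z\in S_x$.
By (R1), they form at most a $2^{-b}$ fraction of all transversals of the parts.
Give each of them weight $1/(|R|M)$.
The total weight is between $\gamma$ and $1$.
Any two coordinates of a random element of $R$ are independent and uniform.
So (R3) implies that the copies through an edge between parts $A$ and $A'$ have total weight at most $1/(|A||A'|)$.

Let $\Gamma$ be obtained by blowing up the vertices of each part equally so that all parts have the same large size $m$, and let $n=m|K|$.
Every endomorphism of $K$ is an automorphism.
Hence, every copy of $H$ in $\Gamma$ contains a lift of one of the above copies of $K$, and
$\Gamma$ has $O\left(2^{-b}n^{|H|}\right)$ copies of $H$.

Next choose a copy of $K$ in $\Gamma_0$ with probability equal to its weight (and choose nothing with the remaining probability).
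Map each vertex $v$ of $H$ to an independent random clone of the vertex of this copy in the part of $\rho(v)$.
If $m$ is large, we get a copy of $H$ with probability at least $\gamma/2$,
while each edge of $\Gamma$ is used with probability at most $|E(H)|/m^2$.
Thus $\Omega(\gamma n^2)$ edges must be deleted to make $\Gamma$ free of $H$.
The theorem follows by taking $b=\tow\left(\left\lfloor c\log\varepsilon^{-1}\right\rfloor\right)$ for a small enough $c>0$.
\end{proof}

\section{Secrets and messages}
\label{sec-secrets}

Most of the additional data in our reductions are of two kinds. Both take values in finite products of cyclic groups.
A {\em secret} is stored as a sum of three {\em shares}, held by three fixed vertices of $G$.
A {\em message} on an edge $uv$ is stored as a sum of two shares, held by $u$ and $v$.
A circuit can read all secrets and messages, and a test on $uv$ can read the messages on $uv$.

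Suppose that one of the secrets, called the {\em seed}, ranges over a set $\Sigma$.
Suppose further that for each $x\in R$ some seeds are declared {\em valid}, and that
$x$ together with a valid seed {\em prescribes} the values of all other secrets and of all messages.
The prescription is {\em smooth} if the following holds for every $x\in R$ and $e\in E$:
if the messages on $e$ have $Y$ possible joint values,
then for each of them, the probability that a uniform seed is valid and prescribes this value is at most $1/Y$.
Smooth prescriptions with independent seeds combine to a smooth prescription.

\begin{lemma}
\label{lm-shares}
Suppose that $z$ consists of the shares of secrets and messages with a smooth prescription, and that for every $x\in R$,
\begin{itemize}
\item every element of $S_x$ is a sharing of a valid seed and of the prescribed values, and
\item for at least $\gamma|\Sigma|$ valid seeds, all such sharings belong to $S_x$.
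\end{itemize}
Then {\rm (R2)} and {\rm (R3)} hold.
\end{lemma}

\begin{proof}
Let $M_0$ be the number of sharings of a fixed list of values, and set $M=M_0|\Sigma|$. Then (R2) is immediate.
Choose a uniform seed and, if it is valid, a uniform sharing of the seed and of the prescribed values.
Each element of $S_x$ appears with probability $1/M$.
The ends of an edge $uv$ hold at most two shares of each secret and at most one share of each message on another edge.
Given the seed, these shares are uniform and independent.
They also hold a uniform sharing of the messages on $uv$.
By smoothness, each value of $(z_u,z_v)$ appears with probability at most $1/(|Z_u||Z_v|)$, which gives (R3).
\end{proof}

We need one more type of relation.
A {\em lookup} at a vertex $u$ consists of two messages $a'$ and $a''$ on two distinct edges at $u$, called the {\em addresses},
a secret binary string $\beta$, called the {\em answer}, and an arbitrary function $F$.
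It is the relation stating that
$$a'=a''\qquad\mbox{and}\qquad F(x_u,a')=\beta\;\mbox{.}$$
The {\em width} of the lookup is the total number of bits of $a'$, $a''$ and $\beta$.
Note that the width does not depend on the amount of data held by $u$.

\section{Forcing relations of a given size}
\label{sec-forcing}

In this section, we prove Theorem~\ref{thm-force} and Proposition~\ref{prop-prog}.
In Subsections~\ref{sub-linear}--\ref{sub-compress}, the integer $N$ is fixed and sufficiently large, and
$\ell$, $\lambda$, $Q$ and $d$ are as in Section~\ref{sec-tests}.

\subsection{Linear equations}
\label{sub-linear}

A {\em sum relation} of dimension $d$ is a relation of the form $\sum_{u\in V}\psi_u(x_u)=0$, where $\psi_u:X_u\to\ZZ_Q^d$ are arbitrary maps.

\begin{lemma}
\label{lm-linear}
If $Q^{51}\le n\le N$, then every relation of size at most $n$ reduces with efficiency $1$ and length $O(n\lambda)$
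to a sum relation whose dimension $d$ is $O(n/\lambda^3)$ and satisfies {\rm (\ref{eq-d})}.
\end{lemma}

\begin{proof}
First store the value of each gate as a secret in $\ZZ_2$.
By Lemma~\ref{lm-shares} with a trivial seed,
the relation reduces with efficiency $1$ to the conjunction of at most $n+1$ conditions,
which state that each gate is evaluated correctly and that the output is $1$.
Each condition involves at most nine bits, and each of these bits is known to a single vertex.
So each condition states that a certain $\{0,1\}$-valued polynomial in these bits vanishes, and
this polynomial is computed by an arithmetic formula of bounded size with integer constants.

Distribute the conditions evenly among the $\lambda^3$ prime factors of $Q$, which are all at least $7$, and fix five vertices $u_1,\ldots,u_5$.
Consider a condition assigned to a prime $p$.
For each node $g$ of its formula, give $u_i$ an element $A_g(i)\in\FF_p$.
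Let $c_1,\ldots,c_5\in\FF_p$ be such that $A(0)=\sum_ic_iA(i)$ for every polynomial $A$ of degree at most four, and
write $\overline{A}_g=\sum_ic_iA_g(i)$. We impose the following equations.
\begin{itemize}
\item The two third differences of $A_g(1),\ldots,A_g(5)$ vanish, i.e.~$A_g$ is a polynomial of degree at most two.
\item If $g$ is a leaf, then $\overline{A}_g$ equals the corresponding bit or constant.
\item If $g$ is the sum of $g'$ and $g''$, then $\overline{A}_g=\overline{A}_{g'}+\overline{A}_{g''}$.
\item If $g$ is the product of $g'$ and $g''$, then $\overline{A}_g=\sum_ic_iA_{g'}(i)A_{g''}(i)$.
\item If $g$ is the root, then $\overline{A}_g=0$.
\end{itemize}
There is no solution if the condition fails.
If it holds, the solutions are exactly the families of polynomials of degree at most two whose constant terms are the values of the nodes.
Any two of the five values of a random such polynomial are independent and uniform.
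Hence, we have a reduction of efficiency $1$, with $M$ being the number of solutions.

Each of the equations states that a sum of terms vanishes, where each term is known to a single vertex.
There are $O(n/\lambda^3)$ equations for each prime.
We add trivial equations so that each prime has the same number $d=\Theta(n/\lambda^3)$ of them, and
combine them by the Chinese Remainder Theorem. The length is $O(n\log\lambda)$.
\end{proof}

\subsection{Progressions}
\label{sub-prog}

\begin{lemma}
\label{lm-cycles}
Every sum relation of dimension $d$ reduces with efficiency $1-O(1/Q)$ and length $O(d\log Q)$
to an intersection of $O(1)$ progression relations.
\end{lemma}

\begin{proof}
We start with an observation on $G$. If $ab\in E$ and $uv$ is an edge of $G-a-b$,
then $uv$ lies in an induced cycle that misses $a$ or $b$.
It is enough to find any cycle through $uv$ in $G-a$ or in $G-b$, since a shortest one is induced.
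If there is none, then $uv$ is a bridge of the connected graph $G-a-b$, and
neither $a$ nor $b$ has neighbours on both sides of this bridge.
But then $\{uv,ab\}$ contains an edge cut of $G$, which is impossible.

Let $f$ range over all pairs formed by a frame and a set of three of its vertices.
Fix invertible coefficients $c_{f,v}$ for these three vertices such that $\sum_vc_{f,v}p_v=0$ for every progression on the frame, and
set $c_{f,v}=0$ for the other vertices.
Each vertex $u$ will hold a list $P_u$ of vectors $p_{f,u}\in\ZZ_Q^d$, one for each $f$ whose frame contains $u$, such that
$$\sigma_u(P_u):=\sum_fc_{f,u}p_{f,u}=\psi_u(x_u)\;\mbox{.}$$
Every vertex lies in an induced cycle, so at least two coefficients of $\sigma_u$ are invertible.
Formally, $z_u$ lists all vectors of $P_u$ except one with an invertible coefficient, and this one is computed from the equation.
Let $R'$ state that the vectors $p_{f,v}$ form a typical progression for each $f$.
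Every family of progressions satisfies $\sum_u\sigma_u(P_u)=0$, which gives (R1).

Fix $ab\in E$. We claim that the lists $P_a$ and $P_b$ and the values $\sigma_u(P_u)$, $u\notin\{a,b\}$, of a family of progressions
can be prescribed arbitrarily subject to $\sum_u\sigma_u(P_u)=0$.
Start with any family that has the required $P_a$ and $P_b$.
Since $G-a-b$ is connected, it suffices to show that for each of its edges $uv$ and each $s\in\ZZ_Q^d$,
we can add $s$ to $\sigma_u$ and $-s$ to $\sigma_v$ without changing $P_a$, $P_b$ or the other values $\sigma$.
Take a frame through $uv$ that misses $a$ or $b$.
Let $u'$ be the one of $a$ and $b$ in the frame if there is one, and any third vertex of the frame otherwise.
For $f$ given by this frame and by $\{u,v,u'\}$, add the progression with $p_{u'}=0$ and $c_{f,u}p_u=s$.
This proves the claim.

The fibres of a surjective group homomorphism have equal sizes.
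So the number $M$ of families of progressions with $\sigma_u(P_u)=\psi_u(x_u)$ for all $u$ is the same for all $x\in R$, and
$(z_a,z_b)$ is uniform for a random such family. This gives (R3).
Since each $\sigma_u$ has two invertible coefficients,
the vectors $p_{f,a}$ and $p_{f,b}$ are independent and uniform for every edge $ab$ of the frame of $f$.
Hence, all the progressions are typical with probability $1-O(1/Q)$, which gives (R2).
\end{proof}

\subsection{Dot product}
\label{sub-dot}

We now show how a circuit can estimate the dot product of a sign vector with a vector held by a vertex, while reading only a few entries of the latter.
The estimate is obtained by sampling, and its accuracy is certified by three tests that almost always pass.
The construction is based on the identity
\begin{equation}
\left(2^{t+1}-1\right)-\left(2^t-1\right)-\left(2^t-1\right)=1\;\mbox{.}
\label{eq-three}
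\end{equation}
If $t\ge 0$ is chosen with probability $2^{-t-1}$ and the three terms are put in a random order,
then each of them has a symmetric distribution of bounded entropy.

\begin{lemma}
\label{lm-dot}
Let $u\in V$ and let $T\in\{0,\ldots,Q-1\}^d$ be a function of $x_u$.
There exist a seed, messages and tests on three edges at $u$, three lookups at $u$ of width at most $Q^{10}$, and a circuit with $O(d\lambda)$ gates
with the following properties.
The seed, the messages and the answers have $O(d)$ bits.
Given $\omega\in\{-1,+1\}^d$ and the seed, the circuit decides whether the seed is valid and computes the prescribed messages.
Given also the answers, it computes an integer $D$. For all $\omega$ and $T$,
\begin{enumerate}
\item[(i)] the prescription is smooth,
\item[(ii)] with probability $1-O(1/Q)$, a uniform seed is valid and the prescribed messages pass the tests, and
\item[(iii)] if the seed is valid, the messages are as prescribed, the tests pass and the lookups hold, then $|D-\scalar{\omega}{T}|\le d/Q^3$.
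\end{enumerate}
The two prescribed addresses of each lookup are equal.
\end{lemma}

\begin{proof}
Let $e_1$, $e_2$ and $e_3$ be three edges at $u$, and index the coordinates by $j\in\{0,\ldots,d-1\}$.
Choose an integer $\tau\le\ell$ such that $k=d/2^\tau$ satisfies $Q^9\le k<2Q^9$.
We first describe an ideal random experiment and then implement it with a seed.

{\em Symbols.}
Let $J_1$, $J_2$ and $J_3$ be random sets, each containing every coordinate with probability $2^{-\tau}$.
For each $j$, choose $i_j\in\{1,2,3\}$ uniformly, and
choose $t_j\in\{0,\ldots,\tau\}$ so that each $t<\tau$ has probability $2^{-t-1}$ and $\tau$ has probability $2^{-\tau}$.
All these choices are independent.
For each $j$, every edge $e_i$ receives one of the symbols $0,\pm1,\ldots,\pm\tau,\infty$ according to the following table.
\begin{center}
\begin{tabular}{|l|c|c|}
\hline
 & $i=i_j$ & $i\ne i_j$ \\
\hline
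$t_j=0$ & $\omega_j$ & $-\omega_j\tau$ if $j\in J_i$, and $0$ otherwise \\
$0<t_j<\tau$ & $\omega_j(t_j+1)$ & $-\omega_jt_j$ \\
$t_j=\tau$ & $0$ & $\infty$ \\
\hline
\end{tabular}
\end{center}
The symbols received by a single edge are independent, and their distribution does not depend on $\omega$.
Indeed, each of $+s$ and $-s$ has probability $2^{-s}/3$ for $1\le s\le\tau$,
the symbol $0$ has probability $1/3$, and $\infty$ has probability $2^{1-\tau}/3$.

Let the value of $\pm s$ be $\pm(2^s-1)$, and let $0$ and $\infty$ have value zero.
Let $D_i$ be the sum over $j$ of $T_j$ times the value of the $j$-th symbol of $e_i$.
The test on $e_i$ is that $|D_i|\le d/(4Q^3)$.
The mean of $D_i$ is zero and its variance is at most $2^{\tau+1}dQ^2=2d^2Q^2/k$.
Hence, the test fails with probability at most $32Q^8/k=O(1/Q)$.
Let $J^*_i$ be the set of $j\in J_i$ with $t_j=0$ and $i_j\ne i$, and set
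$$D=\left(2^\tau-1\right)\sum_{i=1}^3\sum_{j\in J^*_i}\omega_jT_j\;\mbox{.}$$
By (\ref{eq-three}), every outcome of the experiment satisfies
\begin{equation}
D_1+D_2+D_3=\sum_{j:\,t_j<\tau}\omega_jT_j-D\;\mbox{.}
\label{eq-estimate}
\end{equation}

{\em The seed.}
Set $k'=\lceil 2k\rceil$.
The set $J_i$ is generated from a uniform address $a^i=(\pi_0,\pi_1,\ldots,\pi_{k'})\in\ZZ_{Q^{11}}\times\ZZ_d^{k'}$.
Let $P$ be a Poisson variable with mean $-d\ln(1-2^{-\tau})\le 1.1k$.
The set hit by $P$ independent uniform coordinates has exactly the ideal distribution of $J_i$.
To each $s\in\{0,\ldots,k'\}$, assign $\lfloor Q^{11}\Pr(P=s)\rfloor$ values of $\pi_0$, and for these values set $J_i=\{\pi_1,\ldots,\pi_s\}$.
The remaining values of $\pi_0$, which form an $O(1/Q)$ fraction, make the seed invalid.

The {\em run} of $s\in\{1,\ldots,\tau\}$ is the binary string $0^{s-1}1$, and the run of $\infty$ is $0^\tau$.
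Split the coordinates into {\em blocks} of $\ell^2$ consecutive ones (the last may be shorter).
The seed contains the indices $i_j$ and, for each block, a string of $4\ell^2$ bits.
We read one run from this string for each coordinate $j$ of the block, and
set $t_j=s-1$ for the run of $s$ and $t_j=\tau$ for the run of $\infty$.
The seed is invalid if the string is exhausted too early.
Observe that the probability that the seed is valid and produces a given outcome is at most the ideal probability of this outcome.

{\em The messages.}
The edge $e_i$ gets the two addresses $a^{i'}$, $i'\ne i$, and a {\em word} that encodes its symbols.
The word has an element of $\ZZ_3$ and a sign for each coordinate, and a string of $4\ell^2$ bits for each block.
The element of $\ZZ_3$ is zero for the symbol $0$, and it is a random non-zero element otherwise.
The sign is that of the symbol, and it is random for $0$ and $\infty$.
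The string of a block is the concatenation of the runs of the absolute values of its non-zero symbols, followed by random bits.
All the random bits used here are a part of the seed, and the seed is invalid if the runs do not fit.
The word determines the symbols, so the test on $e_i$ can be evaluated; a word that cannot be decoded fails the test.

In the ideal experiment, a coordinate has a given element of $\ZZ_3$, a given sign and a given run of length $s$ with probability $2^{-s}/6$,
where $s=0$ if the element of $\ZZ_3$ is zero.
So no word is produced with probability larger than under the uniform distribution.
The word of $e_i$ does not depend on the addresses $a^{i'}$, $i'\ne i$, which are uniform. This proves (i).

The $i$-th lookup uses the copies of $a^i$ on the two edges other than $e_i$, and
its function $F$ lists $T_{\pi_1},\ldots,T_{\pi_{k'}}$. Its width is $O(k\ell)\le Q^{10}$.

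{\em Validity.}
Split the coordinates also into {\em segments} of $Q^{20}$ consecutive ones.
We further declare the seed invalid if two of the entries $\pi_1,\ldots,\pi_{k'}$ of one address lie in the same segment, or
if $t_j=\tau$ for more than $2k$ coordinates.
These events have probability $O(k^2Q^{20}/d)$ and $O(1/k)$, respectively.
The length of a run is dominated by a geometric variable with mean two.
By Hoeffding's inequality, $\ell^2$ independent runs need more than $4\ell^2$ bits with probability at most $e^{-\ell^2/2}$, and
there are at most $N\le 2^\ell$ blocks. This proves (ii).
Under the assumptions of (iii), the answers determine $D$, and
(\ref{eq-estimate}) gives $|D-\scalar{\omega}{T}|\le 3d/(4Q^3)+2kQ\le d/Q^3$.

{\em The circuit.}
Comparing each entry $\pi_s$ with each segment, and passing to the right segment the position of $\pi_s$ in it,
takes $O(k\ell^2d/Q^{20})=O(d)$ gates.
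A segment receives at most one position from each address.
A decoder of linear size in each segment then produces the indicator vector of $J_i$.
In the same way, a multiplexer in each segment retrieves $\omega_j$ and the membership of $j$ in $J^*_i$ for $j\in J_i$.
Given the indicator vectors, the symbols and the words of one block are computed by a multitape Turing machine in time $O(\ell^2)$.
A computation of such a machine in time $t$ can be performed by a circuit with $O(t\log t)$ gates~\cite{PF},
so all the blocks need $O(d\lambda)$ gates.
Counting the coordinates with $t_j=\tau$ takes $O(d)$ gates, and
the remaining arithmetic takes $k^2\ell^{O(1)}=O(d)$ gates.
\end{proof}

\subsection{Compression}
\label{sub-compress}

A progression has $\Theta(d\log Q)$ bits, but the carries in its equations have only $O(d)$ bits.
We now show that a circuit needs little more than the carries.

\begin{lemma}
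\label{lm-compress}
Every progression relation reduces with efficiency $1-O(1/Q)$ and length $O(d)$
to the intersection of a relation of size $O(d\lambda)$ and of $O(1)$ lookups of width at most $Q^{10}$.
\end{lemma}

\begin{proof}
We first find a matrix $B$ with $\lceil d/\sqrt{Q}\rceil$ rows, $d$ columns, non-negative integer entries and column sums equal to eight
such that $By\ne 0$ for every non-zero $y\in\ZZ^d$ with at most $d/Q$ non-zero entries.
For each column, choose eight rows independently at random.
The probability that some $s\le d/Q$ columns hit at most $4s$ rows is at most
$$\sum_{1\le s\le d/Q}\left(\frac{ed}{s}\right)^s2^{8s}\left(\frac{8s\sqrt{Q}}{d}\right)^{4s}\le\sum_{s\ge 1}\left(\frac{O(1)}{Q}\right)^s<1\;\mbox{.}$$
If $s$ columns hit more than $4s$ rows, then they hit some row exactly once. So $B$ exists.

We use the notation of (\ref{eq-form}).
The vectors $p_v$ form a progression if and only if there are $\kappa_1,\ldots,\kappa_m\in\{0,1\}^d$ with $y_i=Q\kappa_i$.
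We introduce secrets $\kappa_i\in\{0,1\}^d$ and prescribe them in this way.
For arbitrary values of $p_v$ and $\kappa_i$, consider
$$\Phi=\sum_{i=1}^m\|y_i-Q\kappa_i\|^2=\sum_eq_e-2Q\sum_{i=1}^m\scalar{\kappa_i}{p_{v_{i-1}}+p_w-p_{v_i}}+Q^2\sum_{i=1}^m\|\kappa_i\|^2\;\mbox{.}$$
Write $2\scalar{\kappa_i}{p_v}=\scalar{\omega_i}{p_v}+\scalar{\mathbf{1}}{p_v}$, where $\omega_i=2\kappa_i-\mathbf{1}$.
The last term is known to $v$.
Apply Lemma~\ref{lm-dot}, with independent seeds, to each of the $3m$ dot products $\scalar{\omega_i}{p_v}$ that appear, and
prescribe the correct answers to the lookups.
Let $\widetilde\Phi$ be obtained from the above expression by replacing these dot products with their estimates, and $\sum_eq_e$ with $\lfloor\sum_e\mu_e\rfloor$.

The tests are those from Lemma~\ref{lm-dot} and the inequalities $|q_e-\mu_e|\le d/Q^2$.
The new relation consists of the lookups and of the following conditions:
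\begin{itemize}
\item the seeds are valid and the messages are those computed from the seeds and the vectors $\omega_i$,
\item $\widetilde\Phi\le 5hd/Q^2$, and
\item $Bp_{v_{i-1}}+Bp_w-Bp_{v_i}=Q\,B\kappa_i$ for every $i$.
\end{itemize}
These conditions form a relation of size $O(d\lambda)$.
Indeed, the vertex $v$ supplies $\scalar{\mathbf{1}}{p_v}$ and $Bp_v$ as $O(\ell d/\sqrt{Q})=O(d)$ input bits,
the vectors $B\kappa_i$ are obtained by counting $O(d)$ bits in total, and
each row of the last condition needs $O(\ell^2)$ further gates.

Suppose that the tests, the lookups and the first condition hold. By Lemma~\ref{lm-dot}(iii),
\begin{equation}
|\Phi-\widetilde\Phi|\le\frac{hd}{Q^2}+1+3hQ\cdot\frac{d}{Q^3}\le\frac{5hd}{Q^2}\;\mbox{.}
\label{eq-phi}
\end{equation}
If the second condition holds as well, then $\Phi\le d/Q$, so each integer vector $y_i-Q\kappa_i$ has at most $d/Q$ non-zero entries.
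The third condition then forces $y_i=Q\kappa_i$.
Hence, if $z\in S_x$, then the vectors $p_v$ form a typical progression, and all secrets and messages have the prescribed values.
In particular, (R1) holds.

Conversely, let $x\in R$ and let everything be as prescribed.
By Lemma~\ref{lm-dot}(ii), the seeds are valid and the tests pass with probability $1-O(1/Q)$.
In that case, the second condition follows from $\Phi=0$ and (\ref{eq-phi}), and the other conditions and the lookups hold by the prescription.
Lemma~\ref{lm-shares} now gives (R2) and (R3).
\end{proof}

\subsection{Lookups}
\label{sub-lookups}

The next reduction loses a constant factor.
It is essential that this factor does not depend on the number of lookups.

\begin{lemma}
\label{lm-lookups}
The intersection of a relation of size at most $n$ and of lookups of total width $b$
reduces with efficiency $\Omega(1)$ and length $O(b^2)$ to a relation of size $n+O(b^2)$.
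\end{lemma}

\begin{proof}
Lookups at the same vertex with the same two edges can be concatenated into one.
This leaves $O(1)$ lookups, which we remove one at a time.
So consider a single lookup at $u$ with addresses $a'$ and $a''$ on edges $e'$ and $e''$.

By the Gilbert--Varshamov bound, the possible answers can be encoded by a binary linear code
of length $m=O(b)$ divisible by four and of minimum distance at least $m/4$.
Let $c(\beta)\in\{-1,+1\}^m$ be the codeword of $\beta$ written with signs.
The seed is a vector $\xi\in\ZZ_{4m}^m$, and all seeds are valid.
We prescribe the message $\xi'=\xi$ on $e'$ and the message $\xi''=\xi+c(\beta)$ on $e''$. This prescription is smooth.
We replace the lookup with the conditions that $a'=a''$ and that $\xi'$ and $\xi''$ are as prescribed, which need $O(b^2)$ gates.
The tests on $e'$ and $e''$ are that, modulo $4m$,
$$\scalar{c(F(x_u,a'))}{\xi'}\in[0,m/4)\qquad\mbox{and}\qquad\scalar{c(F(x_u,a''))}{\xi''}\in[m,5m/4)\;\mbox{.}$$

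If the new conditions hold, the two dot products differ by $\scalar{c(F(x_u,a'))}{c(\beta)}$.
This number is $m$ if $F(x_u,a')=\beta$, and it lies in $[-m,m/2]$ otherwise.
So both tests can pass only if the lookup holds.
If it holds, they pass for exactly $1/16$ of the seeds, since the first dot product is uniform in $\ZZ_{4m}$.
The lemma follows from Lemma~\ref{lm-shares}.
\end{proof}

\subsection{Tower function}
\label{sub-tower}

\begin{proof}[Proof of Theorem~\ref{thm-force}]
We first show that if $N$ exceeds a suitable constant $N_0$,
then every relation of size at most $N$ reduces with efficiency $\Omega(1)$ and length $O(N\lambda)$ to a relation of size at most $2^{\lambda^4}$.

We maintain an intersection of some lookups and of a relation of size at most $n\le N$.
As long as $n\ge Q^{51}$, we apply Lemma~\ref{lm-linear} to this relation, then Lemma~\ref{lm-cycles}, and then Lemma~\ref{lm-compress} to each progression relation,
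carrying the earlier lookups along.
Such a round has efficiency $1-O(1/Q)$ and length $O(n\lambda)$, it adds $O(1)$ lookups of width at most $Q^{10}$, and
it replaces $n$ with $O(d\lambda)=O(n/\lambda^2)\le n/2$.
So there are at most $\ell$ rounds, their total efficiency is $1-O(\ell/Q)\ge 1/2$, and their total length is $O(N\lambda)$.
We finish with a single application of Lemma~\ref{lm-lookups},
which gives a relation of size $Q^{51}+O(\ell^2Q^{20})\le 2^{\lambda^4}$.

We now repeat this with $2^{\lambda^4}\le N/2$ in place of $N$.
Each repetition replaces $\lambda$ with $\lceil 4\log\lambda\rceil$.
Hence, a relation of size at most $n$ is reduced to a relation of size at most $N_0$ after $O(\log^* n)$ repetitions,
with efficiency $2^{-O(\log^* n)}$ and length $O(n\log\log n)$.

It remains to force a relation of size at most $N_0$.
Let $z_u$ be a guess of all the input bits of the circuit.
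The test on $uv$ is that $z_u=z_v$, that the guess is correct on the inputs supplied by $u$ and $v$, and that the circuit accepts it.
Since $G$ is connected, $S_x$ has one element if $x\in R$ and it is empty otherwise.
So (R1)--(R3) hold with $M=|Z_u|^2\le 4^{N_0}$ and $\gamma=1/M$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-prog}]
Lemmas~\ref{lm-compress} and~\ref{lm-lookups} reduce the given relation with efficiency $\Omega(1)$ and length $O(d)$ to a relation of size $O(d\lambda)$.
By Theorem~\ref{thm-force}, this relation can be forced with efficiency $2^{-O(\log^* N)}$ and length $O(d\lambda^2)$.
\end{proof}

\section*{Concluding remark}

This paper does not improve the bounds for $K_3$, for $K_4$ or for odd cycles; in particular, the $(6,3)$-problem remains open.
Five vertices are used in Lemma~\ref{lm-linear}, where a product of two quadratic polynomials is interpolated.
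Three edges at each vertex are used in Lemma~\ref{lm-dot}, and this seems to be the more serious restriction.
The identity (\ref{eq-three}) has no analogue with two terms:
if random variables $A$ and $1-A$ were both symmetric, then the distribution of $A$ would be invariant under a shift by two.
It would be interesting to know whether this reflects a real difference,
i.e.~whether the triangle removal lemma holds with a tower of bounded height.

\end{document}
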